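\documentclass[12pt]{article}
\usepackage{amssymb,amsthm,amsmath}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\Q}{{\mathbf Q}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\Aut}{{\rm Aut}}

\begin{document}

\title{Tori, Klein bottles and the loss of hyperbolicity in random 2-complexes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

{\small {\bf Abstract:} We show that the fundamental group of a Linial--Meshulam random 2-complex does not pass directly from hyperbolic to trivial. For $p=c/\sqrt n$ with $c<c_*=3\sqrt3/16$, the probability that it is hyperbolic tends to $e^{-\lambda(c)}$, where $\lambda$ is the generating function of triangulated tori and Klein bottles. This limit falls from $1$ to $0$ as $c$ grows from $0$ to $c_*$. More precisely, up to $p=(1-n^{-\delta})c_*/\sqrt n$ the group of every subcomplex is hyperbolic relative to the tori and Klein bottles which that subcomplex contains. In the same range all torsion has order two and every contractible subcomplex is collapsible.}

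\section{Introduction and statements of the main results}

The random 2-complex $Y\in Y(n,p)$ of Linial and Meshulam \cite{LM} has $n$ vertices and all possible edges, and each triangle is a face with probability $p$, independently of the others. Babson, Hoffman and Kahle \cite{BHK} found that $\pi_1(Y)$ obeys the same dichotomy as Gromov's random groups. A.a.s.\footnote{That is, with probability tending to $1$ as $n\to\infty$.} it is nontrivial and hyperbolic if $p\ll n^{-1/2-\epsilon}$ for a fixed $\epsilon>0$, and it is trivial if $np^2-3\log n\to\infty$.

Costa and Farber \cite{CF} studied the first range in detail. They proved that all subcomplexes of $Y$ are uniformly hyperbolic, that $Y$ contains no torus, and that there is no $m$-torsion for any given odd prime $m$. They also verified Whitehead's asphericity conjecture for subcomplexes of $Y$; that conjecture has now been proved in general \cite{BIKM}. As the outstanding challenge they posed the analysis of what happens around $p=n^{-1/2}$.

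The range of triviality was later extended in \cite{GW}, \cite{KPS} and \cite{LP}. Put
$$\gamma=256/27,\qquad c_*=\gamma^{-1/2},\qquad p_*=c_*\,n^{-1/2},$$
where $\gamma$ is Tutte's growth constant for planar triangulations \cite{Tu}. Luria and Peled \cite{LP} showed that $Y$ is a.a.s.\ simply connected for $p=c/\sqrt n$ with $c>c_*$, and conjectured that $c_*$ is sharp.

The subject of this paper is the geometry of the group below $p_*$. It turns out that the dichotomy fails there: a third phase, in which the group contains $\Z^2$, separates the hyperbolic phase from the trivial one.

By a {\it flat surface} we mean a simplicial complex homeomorphic to the torus or to the Klein bottle. Let
$$\lambda(c)=\sum_T\frac{c^{f(T)}}{|\Aut(T)|}=\frac{c^{14}}{42}+\dots,$$
where $T$ runs over the isomorphism types of flat surfaces and $f(T)$ is the number of faces.

\vskip 0.3cm
\noindent{\bf Theorem A.} [See \S\ref{secrandom}] {\it The series $\lambda(c)$ converges for $0\le c<c_*$, and $\lambda(c)\to\infty$ as $c\uparrow c_*$. If $p\sqrt n\to c\in[0,c_*)$ then
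$$\PP\big(\pi_1(Y)\mbox{ is hyperbolic}\big)\to e^{-\lambda(c)}.$$
Moreover, the number of conjugacy classes of maximal virtually $\Z^2$ subgroups of $\pi_1(Y)$ converges in distribution to a Poisson variable with mean $\lambda(c)$.}
\vskip 0.3cm

Thus the group is a.a.s.\ hyperbolic whenever $p\ll n^{-1/2}$, and the threshold for losing hyperbolicity is coarse. Theorem A is deduced from a structure theorem which is valid up to polynomial distance from $p_*$.

\vskip 0.3cm
\noindent{\bf Theorem B.} [See Theorem \ref{structure} and \S\ref{secrandom}] {\it There is $\delta>0$ such that for $p\le(1-n^{-\delta})p_*$ the following holds a.a.s. For every connected subcomplex $Y'\subset Y$, the flat surfaces in $Y'$ are $\pi_1$-injective and $\pi_1(Y')$ is hyperbolic relative to their fundamental groups. In particular, $\pi_1(Y')$ is hyperbolic if and only if $Y'$ contains no flat surface. If also $p\ge n^{-3/5}$, then $\pi_1(Y)$ has second Betti number $(1+o(1))pn^3/6$ and contains a nonabelian free group.}
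\vskip 0.3cm

The last sentence gives, as a by-product, the nontriviality predicted in \cite{LP}. Since the theorem covers all subcomplexes at once, it is also a hitting time result: if the faces are added one by one in random order, hyperbolicity is a.a.s.\ lost exactly when the first flat surface is completed.

\vskip 0.3cm
\noindent{\bf Corollary C.} [See \S\ref{secrandom}] {\it If $p=(1-\eta)p_*$ with $n^{-\delta}\le\eta\to0$, then a.a.s.\ $\pi_1(Y)$ contains $\Z^2$. Hence it is neither hyperbolic nor trivial.}
\vskip 0.3cm

The next result extends Theorem C of \cite{CF} to the whole range and to all orders simultaneously.

\vskip 0.3cm
\noindent{\bf Theorem D.} [See \S\ref{sectorsion}] {\it For $p\le(1-n^{-\delta})p_*$, a.a.s.\ every nontrivial torsion element in the fundamental group of any subcomplex of $Y$ has order two.}
\vskip 0.3cm

One aim of \cite{CF} was to test open problems of two-dimensional topology on random complexes. The Andrews--Curtis conjecture passes this test.

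\vskip 0.3cm
\noindent{\bf Corollary E.} [See \S\ref{sectorsion}] {\it For $p\le(1-n^{-\delta})p_*$, a.a.s.\ every contractible subcomplex of $Y$ is collapsible.}
\vskip 0.3cm

Our exponent $\delta$ is very small, and we prove nothing about the window $|p/p_*-1|<n^{-\delta}$ in which the group finally collapses.

The proof uses the classification of minimal cycles in \cite{CF}, and the device of filtering the image of a diagram by multiplicity, which comes from \cite{BHK} and the appendix of \cite{CF}. Those papers apply the device to complexes of bounded size. Here the complexes have size up to a power of $n$, and each singular edge carries entropy. We compensate for this by weighting the filtration with a concave function (Lemma \ref{weights}). The passage from small diagrams to large ones uses planar separators, in the spirit of the Cheeger inequality argument of \cite[\S5]{CF}.

We end the introduction with our terminology. A {\it 2-complex} is a finite simplicial complex of dimension at most 2. The {\it degree} of an edge is the number of faces containing it, and a {\it side} is a face together with one of its edges. A complex is {\it pure} if it is a union of faces. A pure complex is {\it closed} if no edge has degree one, and {\it strongly connected} if any two faces are joined by a chain of faces in which consecutive ones share an edge. Betti numbers are rational. For a pure complex $X$ with $v$ vertices and $f$ faces we put
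$$b(X)=\#\{e:\deg e=1\},\quad x(X)=\sum_e(\deg e-2)_+,\quad s(X)=\sum_{\deg e\ne2}\deg e,$$
so that $s\le b+3x$. Counting sides gives
\begin{equation}\label{nu}
\nu(X):=v-\frac f2=\chi(X)+\frac{b(X)-x(X)}2 .
\end{equation}
The condition $\mu(X)>1/2$ of \cite{CF} is the condition $\nu(X)>0$. For any set of faces, the edges of odd degree form a cycle mod 2, so their number is either zero or at least three. We call this the {\it parity rule}.

\section{Topology of minimal cycles in the borderline case}

A {\it minimal cycle} is a pure complex $Z$ with $b_2(Z)=1$ whose proper subcomplexes all have $b_2=0$. It is closed and strongly connected. A face $\sigma\subset Z$ is {\it removable} if $\partial\sigma$ is null-homotopic in $Z-{\rm Int}\,\sigma$. We use two results of \cite[Corollary 2.6 and Lemma 2.7]{CF}:
\begin{enumerate}
\item[(CF1)] A minimal cycle with $\nu>0$ has a removable face.
\item[(CF2)] A closed strongly connected complex with $b_2=0$ and $\nu>0$ is homeomorphic to the projective plane $P^2$.
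\end{enumerate}
We need to extend both to $\nu=0$.

Suppose that the link of a vertex of $X$ is the union of two subgraphs, each having an edge, which meet in at most one vertex. {\it Splitting} the vertex means replacing it by two vertices with these subgraphs as links. The new complex $X'$ has the same faces as $X$, and $\nu(X')=\nu(X)+1$. If the subgraphs meet, the natural map $X'\to X$ folds two adjacent edges and is a homotopy equivalence. Otherwise it identifies two vertices. In both cases it is an isomorphism on $H_2$.

\begin{lemma}\label{cycles}
A minimal cycle $Z$ with $\nu(Z)\ge0$ is a torus or has a removable face.
\end{lemma}
\begin{proof}
By (CF1) we may assume $\nu(Z)=0$. If a vertex can be split, we obtain a minimal cycle with $\nu=1$, and the image of its removable face is removable in $Z$. So we may also assume that every link is connected and has no cut vertex.

If $x(Z)=0$ then $Z$ is a closed surface with $\chi=0$ and $b_2=1$, that is, a torus. Suppose $x(Z)>0$, and let $E$ be the union of the edges of degree at least 3. A vertex on exactly one edge of $E$ would have a bouquet of circles as its link, and this has a cut vertex. Hence $E$ has minimal valence at least 2, and $x(Z)\ge3$. By (\ref{nu}), $x(Z)=2\chi(Z)\le4$, so $x(Z)=4$ and $\chi(Z)=2$. The parity rule excludes a triangle with degrees $3,3,4$. Thus $E$ is a 4-cycle of edges of degree 3, and the link of each of its vertices is a theta graph.

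Cutting $Z$ along $E$ therefore gives a compact surface of Euler characteristic 2 whose boundary covers $E$ three times. Every component has boundary, so at least two components $D_1,D_2$ are discs. One of them, say $D_1$, covers $E$ once. The boundary of a face $\sigma\subset D_2$ is homotopic in $D_2-{\rm Int}\,\sigma$ to a power of $E$, and $E$ bounds $D_1$. So $\sigma$ is removable.
\end{proof}

\begin{lemma}\label{closed}
Let $X$ be closed and strongly connected, with $b_2(X)=0$ and $\nu(X)\ge0$. Then either $X$ is a Klein bottle, or $\pi_1(X)$ is a nontrivial free product of copies of $\Z$ and $\Z_2$.
\end{lemma}
\begin{proof}
By (\ref{nu}), $x(X)\le2\chi(X)\le2$. If $x(X)=0$ then $X$ arises from a closed connected nonorientable surface by identifying vertices. Each identification lowers $\chi$ by one, so either the surface is $P^2$ or $X$ is a Klein bottle.

If $x(X)>0$ then $b_1(X)=0$, and by the parity rule one edge has degree 4 and all others have degree 2. The link of an endpoint of this edge contains a figure eight. Splitting off one of its loops gives a homotopy equivalent complex with all edges of degree 2. Such a complex is homotopy equivalent to a wedge of circles and at least one closed surface. Since $b_1=b_2=0$, it is a wedge of projective planes.
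\end{proof}

\section{Sparse complexes and their cores}\label{secsparse}

Fix $\theta=10^{-3}$.

\begin{definition}
A 2-complex is $(\Lambda,N)$-sparse if each strongly connected pure subcomplex $X$ with at most $N$ faces satisfies
\begin{equation}\label{sparse}
f(X)/\Lambda\ \le\ \nu(X)+\theta\,(s(X)+1).
\end{equation}
\end{definition}

This property passes to subcomplexes. The following theorem is proved in the Appendix.

\begin{theorem}\label{random}
There is $\delta_0>0$ with the following property. If $p\le(1-\eta)p_*$, where $0<\eta=\eta(n)<1$, then a.a.s.\ $Y\in Y(n,p)$ is $(\eta^{-1}\log n,\,n^{\delta_0})$-sparse and contains at most $n^{2.02}$ minimal cycles with at most $n^{\delta_0}$ faces.
\end{theorem}

The rest of this section and all of \S\ref{seciso} are deterministic. There $Y$ denotes a connected $(\Lambda,N)$-sparse complex with
\begin{equation}\label{range}
\Lambda\ge1,\qquad N\ge C_1\Lambda^{20},
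\end{equation}
where $C_1$ is a large absolute constant. A subcomplex is {\it small} if it has at most $N$ faces.

\begin{lemma}\label{size}
Let $X\subset Y$ be small, pure and strongly connected, with $b(X)\le1$ and $\chi(X)\le2$. Then $\nu(X)\ge0$ and $f(X)\le3\Lambda$.
\end{lemma}
\begin{proof}
By (\ref{nu}) we have $\nu\le5/2$ and $x\le5-2\nu$, so $s\le16-6\nu$. Then (\ref{sparse}) gives $0<f/\Lambda\le\nu+\theta(17-6\nu)$. Both claims follow, since $2\nu$ is an integer.
\end{proof}

As long as there is a small minimal cycle which is not a torus, delete a removable face from it; this is possible by Lemmas \ref{size} and \ref{cycles}. We arrive at a subcomplex $Y_0\subset Y$ with the same fundamental group, {\it in which every small minimal cycle is a torus}.

\begin{definition}
A small strongly connected pure subcomplex $B\subset Y$ is critical if $\nu(B)=0$, $b(B)\le1$, and either $b_2(B)=0$ or $B$ is a torus.
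\end{definition}

Small flat surfaces are critical. A critical complex has $\chi\le1$, hence $x\le3$, $s\le10$ and $f\le3\Lambda$.

We now rewrite (\ref{sparse}) relative to critical complexes. Let $B$ be a union of $j\ge1$ pairwise edge-disjoint critical complexes. Let $Q$ be a nonempty set of faces outside $B$ such that $X=B\cup Q$ is small and strongly connected. Write $\deg_Qe$ for the number of faces of $Q$ containing $e$, and put
$$b=\#\{e\not\subset B:\deg_Qe=1\},\qquad t=\sum_{e\not\subset B}(\deg_Qe-2)_++\sum_{e\subset B}\deg_Qe .$$
Strong connectivity gives $t\ge j$, so $s(X)\le10j+b+3t\le b+13t$. Let $h=\dim H_2(X,B;\Q)$. Since $\nu(B)\le0$ and $\chi(X,B)\le h$, formula (\ref{nu}) gives $\nu(X)\le h+(b-t)/2$. Therefore
\begin{equation}\label{rel}
0<f(X)/\Lambda\le h+\frac{b-t}2+\theta\,(b+13t+1).
\end{equation}

\begin{lemma}\label{relcycle}
Let $B_*$ be a union of pairwise edge-disjoint critical complexes. Let $z$ be a rational 2-chain supported on at most $N/(10\Lambda)$ faces outside $B_*$. If $\partial z$ is supported in $B_*$, then $\partial z=0$.
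\end{lemma}
\begin{proof}
The chains outside $B_*$ with boundary in $B_*$ form a vector space. Each element is a combination of elements of minimal support whose supports lie within its own. So if the lemma fails, it fails for some $z$ whose support $Q$ is minimal in this space. Then $Q$ is connected through edges outside $B_*$, and none of these edges has degree one in $Q$.

Let $B$ be the union of those of the given critical complexes which share an edge with $Q$. Then $X=B\cup Q$ is strongly connected and has at most $(1+9\Lambda)|Q|\le N$ faces. We have $h=1$ by minimality, $b=0$, and $t\ge3$ because $\partial z$ is a nonzero cycle. This contradicts (\ref{rel}).
\end{proof}

\begin{lemma}\label{overlap}
Let $B$ be critical.
\begin{enumerate}
\item[(a)] $B\subset Y_0$.
\item[(b)] If $P$ is critical or is a small projective plane, and $P$ shares an edge with $B$, then $P\subset B$.
\item[(c)] The union of two distinct small projective planes in $Y_0$ which share an edge is critical.
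\end{enumerate}
\end{lemma}
\begin{proof}
(a) Suppose that a small minimal cycle $Z$ shares a face with $B$. By Lemmas \ref{size} and \ref{relcycle}, the part of its fundamental cycle outside $B$ is a cycle, so it vanishes by minimality. Hence $Z\subset B$, and so $Z=B$ is a torus. Thus no face of $B$ was deleted.

(b) Suppose that the set $Q$ of faces of $P$ outside $B$ is nonempty, and apply (\ref{rel}) to $X=B\cup P$. Here $b\le1$ and $t\ge1$. If $h=0$ then (\ref{rel}) forces $b=t=1$. Then $Q$ has exactly two edges of odd degree, contrary to the parity rule.

If $h>0$ then $Q$ carries a 2-cycle by Lemma \ref{relcycle}. So $P$ is a torus with no face in $B$. Let $P$ and $B$ have $V\ge2$ common vertices. Their common edges form a graph on the torus, so there are at most $3V$ of them. Hence $\nu(X)=-V$ and $s(X)\le10+18V$, contradicting (\ref{sparse}).

(c) The union $X$ is closed, strongly connected and small. It contains no torus, since by (b) a torus in $X$ would contain one of the planes. So $b_2(X)=0$. Now $\nu(X)\ge0$ by Lemma \ref{size}, and $\nu(X)>0$ is excluded by (CF2).
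\end{proof}

The {\it cores} of $Y$ are the critical complexes together with those small projective planes of $Y_0$ which lie in no critical complex. By Lemma \ref{overlap} they are pairwise edge-disjoint subcomplexes of $Y_0$, and each has at most $3\Lambda$ faces. An edge or a face of $Y_0$ is {\it ordinary} if it lies in no core.

\begin{lemma}\label{coregroups}
Let $P$ be a core which is not a flat surface. Then $\pi_1(P)$ is a free product of copies of $\Z$ and $\Z_2$. If it is trivial then $P$ collapses to a graph.
\end{lemma}
\begin{proof}
Collapse edges of degree one as long as possible. Then $\pi_1(P)$ is the free product of a free group and the groups of the remaining strongly connected components. These components are closed, with $b_2=0$ and, by Lemma \ref{size}, $\nu\ge0$. None is a Klein bottle, since that would be a core itself. Apply Lemma \ref{closed}.
\end{proof}

For a set $Q$ of ordinary faces, let $b^\circ(Q)$ be the number of ordinary edges with $\deg_Qe=1$, and let $x^\circ(Q)$ be the sum of $(\deg_Qe-2)_+$ over ordinary edges.

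\begin{proposition}\label{expansion}
If $Q$ consists of at most $N/(100\Lambda^2)$ ordinary faces, then
$$x^\circ(Q)\le2\,b^\circ(Q)\qquad\mbox{and}\qquad|Q|\le2\Lambda\,b^\circ(Q).$$
\end{proposition}
\begin{proof}
By additivity we may assume that $Q$ is nonempty and connected through ordinary edges. Let $X$ be the union of $Q$ and all cores sharing an edge with $Q$. It is strongly connected and has at most $N/(10\Lambda)$ faces. Put $b=b^\circ(Q)$, and let $t$ be $x^\circ(Q)$ plus the number of sides of $Q$ on core edges. We show that (\ref{rel}) holds with $h\le1$, that $b\ge1$, and that $t\le2$ if $b=1$.

Case A: some of the attached cores are critical. Let $B$ be their union. The faces of $X$ outside $B$ contain no torus, so they carry no 2-cycle. By Lemma \ref{relcycle}, $H_2(X,B;\Q)=0$. So (\ref{rel}) holds with $h=0$ and with the present $b$ and $t\ge1$. It gives $b\ge1$, and $t=1$ if $b=1$.

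Case B: no attached core is critical. Then $X$ contains no torus, so $b_2(X)=0$. Also $b(X)=b$ and $x(X)=t$. Hence $\nu(X)\le1+(b-t)/2$, and (\ref{rel}) with $h=1$ follows from (\ref{sparse}). Suppose $b\le1$. As $X$ has ordinary faces, it is neither critical nor a projective plane. Thus $\nu(X)>0$ by Lemma \ref{size}, and $b\ne0$ by (CF2). So $b=1$ and $t\le2$.

The right side of (\ref{rel}) decreases in $t$. For $b\ge2$ and $t=2b+1$ it is at most $(1-b)/2+\theta(27b+14)<0$. So $t\le2b$ in all cases. Finally, $f(X)/\Lambda\le1+b/2+\theta(b+1)\le2b$.
\end{proof}

\section{An isoperimetric inequality relative to the cores}\label{seciso}

\begin{lemma}\label{weights}
Let $m$ be a nonnegative integer function on the ordinary faces, supported on at most $N/(100\Lambda^2)$ faces. For an ordinary edge $e$, let $m_1(e)\ge m_2(e)\ge\dots$ be the values of $m$ on the faces containing $e$, followed by zeros. Suppose that
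\begin{equation}\label{balance}
m_1(e)\le\beta_e+\sum_{k\ge2}m_k(e)
\end{equation}
with integers $\beta_e\ge0$. Then $\sum_\sigma m(\sigma)^{5/9}\le40\Lambda\sum_e\beta_e$.
\end{lemma}
\begin{proof}
Put $\phi(u)=u^{5/9}$ and $\kappa=2^{5/9}-1<0.47$. Let $Q_i=\{\sigma:m(\sigma)\ge i\}$ and $w_i=\phi(i)-\phi(i-1)$. By Proposition \ref{expansion},
$$b^\circ(Q_i)-\kappa\,x^\circ(Q_i)\ge0.06\,b^\circ(Q_i)\ge|Q_i|/(40\Lambda).$$
An ordinary edge has degree one in $Q_i$ exactly when $m_2<i\le m_1$. Its contribution to $x^\circ(Q_i)$ is the number of $k\ge3$ with $m_k\ge i$. Multiplying by $w_i$ and summing over $i$, we get
$$\frac1{40\Lambda}\sum_\sigma\phi(m(\sigma))\le\sum_e\Big[\phi(m_1)-\phi(m_2)-\kappa\sum_{k\ge3}\phi(m_k)\Big].$$
The function $u\mapsto\phi(m_2+u)-\phi(m_2)$ is increasing, subadditive and at most $\phi(u)$. For $u\le m_2$, concavity bounds it by $\phi(2u)-\phi(u)=\kappa\phi(u)$. So by (\ref{balance}) each bracket is at most $\phi(\beta_e)\le\beta_e$.
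\end{proof}

A {\it diagram} over $Y_0$ is a van Kampen diagram or a spherical diagram, each 2-cell of which maps isomorphically onto a face. It is {\it reduced} if no two 2-cells with a common edge map to the same face. Every null-homotopic edge loop bounds a reduced diagram \cite{LS}, and $\pi_2(Y_0)$ is generated as a module by reduced spherical diagrams \cite{BP}. Let $A(D)$ be the number of 2-cells of $D$ over ordinary faces. Let $\ell(D)$ be the number of steps of its boundary loop along ordinary edges, so that $\ell(D)=0$ for a sphere.

\begin{theorem}\label{iso}
Every reduced diagram $D$ over $Y_0$ satisfies $A(D)\le C\Lambda^9\,\ell(D)$, where $C$ is an absolute constant.
\end{theorem}
\begin{proof}
Form a graph whose vertices are the $A=A(D)$ cells over ordinary faces, with one edge for each adjacency across an ordinary edge. It is planar and has valence at most 3. By the theorem of Lipton and Tarjan \cite{LT}, there is an absolute constant $C_0\ge1$ such that, for any $r\ge1$, deleting at most $C_0A/\sqrt r$ edges leaves components with at most $r$ vertices. Take $r=(160C_0\Lambda)^{18}$. By (\ref{range}), $r\le N/(100\Lambda^2)$.

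Let $\Pi$ be one of the components, and let $m(\sigma)$ be the number of its cells over $\sigma$. Let $\beta_e$ be the number of their sides over $e$ which lie on the boundary of $D$ or correspond to deleted edges of the graph. Any other side over an ordinary edge $e$ is glued to another cell of $\Pi$, and that cell lies over a different face because $D$ is reduced. This gives (\ref{balance}). As $m\le r$, Lemma \ref{weights} yields $|\Pi|\le40\Lambda r^{4/9}\sum_e\beta_e$. Summing over the components,
$$A\le40\Lambda r^{4/9}\Big(\ell(D)+\frac{2C_0A}{\sqrt r}\Big)=40\Lambda r^{4/9}\,\ell(D)+\frac A2 .\qedhere$$
\end{proof}

\begin{theorem}\label{structure}
Let $Y$ be a connected $(\Lambda,N)$-sparse complex satisfying (\ref{range}).
\begin{enumerate}
\item[(a)] Each core is $\pi_1$-injective.
\item[(b)] Each reduced spherical diagram over $Y_0$ maps into a single core.
\item[(c)] Each flat surface in $Y$ is a core, and $\pi_1(Y)$ is hyperbolic relative to the groups of the flat surfaces.
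\end{enumerate}
\end{theorem}
\begin{proof}
Let $W$ be the union of the cores and the 1-skeleton. The cores are connected and edge-disjoint, so $\pi_1(W)$ is the free product of their groups and a free group $F$. The group $G=\pi_1(Y)=\pi_1(Y_0)$ is the quotient of $\pi_1(W)$ by the boundaries of the ordinary faces.

(a) If a loop in a core dies in $G$, it bounds a reduced diagram with $\ell=0$, and hence with $A=0$. So it dies in $W$, and therefore in the core.

(b) Again $A=0$, and adjacent cells lie over the same core.

(c) We have a finite presentation of $G$ relative to the core groups. Consider a word of length $k$ whose letters are generators of $F$ and elements of core groups. It is represented by a loop with $O(k)$ ordinary edges, the constant depending on $Y$. If the word is trivial in $G$, Theorem \ref{iso} writes it in $\pi_1(W)$ as a product of $O(k)$ conjugates of relators. So the relative Dehn function is linear, which is Osin's definition of relative hyperbolicity \cite{Os}. Hyperbolic peripheral subgroups may be discarded \cite[Theorem 2.40]{Os}. By Lemma \ref{coregroups}, this leaves the groups of the small flat surfaces.

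Finally, suppose that $T\subset Y$ is a flat surface which is not small. Then $T$ is itself sparse and contains no small flat surface. By what we have just proved $\pi_1(T)$ is hyperbolic, which is absurd.
\end{proof}

\section{Tori and Klein bottles in random 2-complexes}\label{secrandom}

Put $\delta=\delta_0/21$ and apply Theorem \ref{random} with $\eta=n^{-\delta}$. Condition (\ref{range}) holds for large $n$. Thus for $p\le(1-n^{-\delta})p_*$, a.a.s.\ Theorem \ref{structure} applies to all connected subcomplexes of $Y$ at once.

We use two standard facts about a relatively hyperbolic group, see \cite{Os}. Distinct conjugates of peripheral subgroups have finite intersection. A subgroup which is neither virtually cyclic nor conjugate into a peripheral subgroup contains a nonabelian free group. It follows that the flat surfaces in $Y$ correspond bijectively to the conjugacy classes of maximal virtually $\Z^2$ subgroups of $\pi_1(Y)$.

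\begin{proof}[Proof of Theorem B]
The first claims are Theorem \ref{structure}(a),(c), together with the fact that a hyperbolic group does not contain $\Z^2$.

Let $p\ge n^{-3/5}$. The group $H_2(\pi_1(Y);\Q)$ is the quotient of $H_2(Y_0;\Q)$ by the spherical classes. By Theorem \ref{structure}(b), these lie in the span of the tori. The number of tori and the number of deleted faces are each at most the number of small minimal cycles, which is at most $n^{2.02}$. Hence
$$b_2(\pi_1(Y))=f(Y)-O(n^{2.02})=(1+o(1))pn^3/6 .$$
So $\pi_1(Y)$ is neither virtually cyclic nor the group of a flat surface, and it contains a nonabelian free group.
\end{proof}

\begin{proof}[Proof of Theorem A]
By Lemma \ref{surfaces} below, there are at most $\gamma^{f/2}f^{O(1)}$ types of flat surfaces with $f$ faces. So $\lambda(c)$ converges for $c<c_*$. It is known that the generating function of simplicial tori, weighted by $1/|\Aut|$, has a logarithmic singularity at weight $\gamma^{-1}$ per vertex; see \cite{FKMS}, which builds on \cite{Ga}. A torus has $f=2v$, so $\lambda(c)\to\infty$ as $c\uparrow c_*$.

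It remains to show that the number of flat surfaces in $Y$ is asymptotically Poisson with mean $\lambda(c)$. Since $\nu(T)=0$, the expected number of copies of a flat surface $T$ is at most $(p\sqrt n)^{f(T)}/|\Aut(T)|$, and it tends to $c^{f(T)}/|\Aut(T)|$. The tail of the sum over $T$ is thus uniformly small, and it suffices to treat finitely many types.

Let $Z$ be a proper nonempty pure subcomplex of $T$. Divide the other faces into classes connected through edges outside $Z$, and let $k$ be the number of classes. Each class has at least three sides on $Z$, by the parity rule. Also $\chi(T,Z)\le\dim H_2(T,Z;\Z_2)=k$. So (\ref{nu}) gives $\nu(Z)\ge3k/2-k>0$.

Consequently, a union of distinct flat surfaces which are not pairwise vertex-disjoint has $\nu<0$. Indeed, add them one at a time: $\nu$ never increases, and it drops at the first overlap. The expected number of copies of such a union is $O(n^\nu)=o(1)$. So only disjoint tuples contribute to the limits of the factorial moments, and the method of moments gives the Poisson limit.
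\end{proof}

\begin{proof}[Proof of Corollary C]
For any $c<c_*$ we eventually have $p\ge c/\sqrt n$. By monotonicity, the probability that $Y$ contains no flat surface is at most $e^{-\lambda(c)}+o(1)$. Let $c\uparrow c_*$ and apply Theorem B.
\end{proof}

\section{Torsion and the Andrews--Curtis conjecture}\label{sectorsion}

\begin{proof}[Proof of Theorem D]
Apply Theorem \ref{structure} to a connected subcomplex $Y'$. Make each core aspherical by attaching cells of dimension at least 3, and let $K$ be the complex so obtained from $Y'_0$. By Theorem \ref{structure}(b), $\pi_2(K)=0$.

In any covering of $K$, a cycle of dimension at least 3 is a sum of cycles in lifts of the enlarged cores. In the universal covering these lifts are contractible, by Theorem \ref{structure}(a). So $K$ is aspherical.

Now take the covering which corresponds to a finite cyclic subgroup $\Gamma$. By Lemma \ref{coregroups}, the lifts are aspherical spaces whose groups have order at most two. So $H_3(\Gamma;\Z)\cong\Gamma$ is generated by elements of order at most two, and $|\Gamma|\le2$.
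\end{proof}

\begin{proof}[Proof of Corollary E]
If $Y'$ is contractible then $Y'_0=Y'$. Its cores are simply connected by Theorem \ref{structure}(a), so they collapse to graphs by Lemma \ref{coregroups}. The image of a reduced spherical diagram is closed, so it cannot lie in such a core. By Theorem \ref{structure}(b), $Y'$ has no reduced spherical diagram. By a theorem of Corson \cite{Co}, a finite simply connected 2-complex with this property is collapsible.
\end{proof}

\section{Appendix: Proof of Theorem \ref{random}}

We need to count complexes with the exact growth rate $\gamma$, losing only a polynomial factor for each singularity. Below, $C$ denotes absolute constants.

We quote two facts about planar triangulations in which loops and multiple edges are allowed. Give each triangle the weight $g=(12\sqrt3)^{-1/2}$.
\begin{enumerate}
\item[(P1)] Let $W_\ell$ be the total weight of rooted planar maps whose root face has degree $\ell$ and whose other faces are triangles, with $W_0=1$. Then
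$$W_\ell=gW_{\ell+1}+\sum_{a+a'=\ell-2}W_aW_{a'}\quad(\ell\ge1),$$
and $W_\ell$ is of order $\rho^\ell(\ell+1)^{-5/2}$ for a constant $\rho$. See \cite{BIPZ}, \cite{Bu}.
\item[(P2)] The rooted triangulations of a 2-gon with two distinct boundary vertices, including the single edge, have total weight $3\sqrt3/4$. Under this weighting the mean number of triangles is finite. See \cite{Kr}, \cite[\S6.1]{CLG}.
\end{enumerate}

A {\it gluing} is a connected closed surface, possibly nonorientable, obtained from triangles by pairing their sides. It is {\it rooted} by marking an oriented side. Its {\it Euler genus} is $2-\chi$. The next proof uses the peeling exploration of \cite{Bu}.

\begin{lemma}\label{gluings}
For $M\ge2$, the rooted gluings with at most $M$ triangles and Euler genus at most $h$ have total weight at most $(CM)^{7h+1}$.
\end{lemma}
\begin{proof}
Reveal a gluing one pair of sides at a time, starting from the root triangle and choosing the next side by a fixed rule. The unpaired sides form cycles, called holes. A hole of length 0 is a completed vertex. The chosen side, on a hole of length $\ell$, is glued in one of four ways:
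\begin{enumerate}
\item to a new triangle, which makes the length $\ell+1$;
\item to a side of the same hole, dividing it into holes of lengths $a$ and $a'$ with $a+a'=\ell-2$;
\item to a side of the same hole with a twist, which makes the length $\ell-2$;
\item to a side of another hole, merging the two.
\end{enumerate}
Call steps 3 and 4 exceptional. The number of triangles minus the number of glued pairs plus the number of holes starts at 2 and ends at $\chi$. It is unchanged by steps 1 and 2, and it drops at exceptional steps. So there are at most $h$ exceptional steps.

Let $\Phi$ be the weight of the revealed triangles times $\prod W_\ell$ over the holes. It starts at $gW_3$ and ends at the weight of the gluing. By (P1), the ratios $\Phi_{\rm new}/\Phi_{\rm old}$ sum to 1 over the steps of types 1 and 2 available at any stage. There are at most $6M$ exceptional options, each with ratio at most $CM^5$.

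Now generate a gluing at random. At each stage, with probability $1/M$ take a uniformly chosen exceptional step, aborting if there is none. Otherwise take a step of type 1 or 2 with probability $\Phi_{\rm new}/\Phi_{\rm old}$. A given gluing needs at most $3M/2$ steps. So it is produced with probability at least its weight times
$$(gW_3)^{-1}(1-1/M)^{3M/2}(6CM^7)^{-h}.$$
These probabilities sum to at most 1, and the lemma follows.
\end{proof}

\begin{lemma}\label{surfaces}
There are at most $\gamma^{F/2}(CF)^{7h+1}$ isomorphism types of connected closed simplicial surfaces with $F$ faces and Euler genus at most $h$.
\end{lemma}
\begin{proof}
We use the classical substitution of 2-gons into edges. Root such a surface $S$ and replace each of its $3F/2$ edges by a triangulated 2-gon as in (P2). This gives a rooted gluing of the same genus.

The gluing determines $S$ and the inserted 2-gons. Indeed, suppose that a face $\sigma$ of $S$ has been located, as the root face has, and let $uw$ be one of its sides. Since $S$ is simplicial, all edges of the gluing from $u$ to $w$ lie in the 2-gon inserted there. Turn around $u$, starting from this side and moving away from $\sigma$. The last edge to $w$ is the far side of the 2-gon, and the next face of $S$ lies behind it.

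The gluings which come from $S$ have total weight
$$g^F(3\sqrt3/4)^{3F/2}=(27/256)^{F/2}=\gamma^{-F/2}.$$
By (P2) and Markov's inequality, at least half of this weight is carried by gluings with at most $CF$ triangles. Apply Lemma \ref{gluings}.
\end{proof}

\begin{lemma}\label{complexes}
Put $d=3s+3-\nu$. The number of isomorphism types of strongly connected pure 2-complexes with given values of $f$, $s$ and $\nu$ is zero unless $d\ge1$, and it is at most $\gamma^{f/2}(2f)^{C_2d}$. Here $C_2\ge1$ is absolute.
\end{lemma}
\begin{proof}
Take the faces of such a complex $X$ and glue them only along the edges of degree 2. This gives a compact surface $S$ with $s$ boundary edges and $k\le\max(1,s)$ components. It has $v(X)+m$ vertices for some $m\ge0$, and $X$ is recovered from it by $m$ identifications of vertices. We have $\chi(S)=\nu+m-s/2$.

The surface $S$ has no loops, and only boundary edges can be parallel. Put a midpoint on each boundary edge, subdivide each face having a boundary side from a new centre, and cone off each boundary circle. The result is a closed simplicial surface $\hat S$ with at most $f+5s\le16f$ faces and at most $3s$ new vertices. The sum $h$ of the Euler genera of its components satisfies
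$$h+m\le2k+s/2-\nu\le5s/2+2-\nu=d-s/2-1 .$$
Hence $d\ge1$, and $h$, $m$, $s$, $k$ are all at most $2d$.

To specify $X$, choose the sizes and genera of the components of $\hat S$, then the components themselves by Lemma \ref{surfaces}, then the three kinds of new vertices, and finally the $m$ identifications. This gives at most $\gamma^{(f+5s)/2}(Cf)^{O(d)}$ possibilities.
\end{proof}

\begin{proof}[Proof of Theorem \ref{random}]
Let $\delta_0=\theta/(10C_2)$ and $N=n^{\delta_0}$. For large $n$ we have $(2N)^{C_2}\le n^{\theta/8}$. Fix $f\le N$, $s$ and $\nu$, and put $u=\eta f/\log n$. By Lemma \ref{complexes}, the expected number of strongly connected pure subcomplexes of $Y$ with these parameters is at most
\begin{equation}\label{moment}
n^{\nu+f/2}p^f\gamma^{f/2}n^{\theta d/8}\le n^{\nu}(1-\eta)^fn^{\theta d/8}\le n^{\nu-u+\theta d/8}.
\end{equation}
Suppose that the parameters violate (\ref{sparse}), that is, $w=u-\nu>\theta(s+1)$. Then $d\le3(s+1)+w\le4w/\theta$, so (\ref{moment}) is at most $n^{-w/2}\le n^{-\theta/2}$. There are $O(N^3)=o(n^{\theta/2})$ choices of parameters. So $Y$ is a.a.s.\ sparse.

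In a sparse complex, a minimal cycle with at most $N$ faces has $0\le\nu\le2$ by the proof of Lemma \ref{size}. Hence it has $x\le4$, $s\le12$ and $d\le39$. By (\ref{moment}), the expected number of complexes with such parameters is $O(Nn^{2+39\theta/8})=O(n^{2.01})$. Markov's inequality completes the proof.
\end{proof}

\end{document}
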